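\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}_d(\R)}
\newcommand{\SL}{\mathrm{SL}_d(\R)}
\newcommand{\Mat}{\mathrm{M}_d}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\V}{\mathcal V}
\newcommand{\RR}{\mathcal R}
\newcommand{\LL}{\mathcal L}
\newcommand{\sv}{\mathsf s}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Open and dense H\"older continuity of Lyapunov exponents]{Open and dense H\"older continuity of Lyapunov exponents without fiber-bunching}
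\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study H\"older continuous $\GL$-cocycles over a mixing two-sided subshift of finite type. We show that on an open and dense set of such cocycles, all Lyapunov exponents of every Gibbs measure are locally H\"older continuous. No fiber-bunching is assumed. In particular, discontinuity points such as those of Bocker and Viana are nowhere dense. On the same set we obtain uniform large deviation estimates and a central limit theorem.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the dependence of Lyapunov exponents on a H\"older cocycle. Let $(\Sigma,\sigma)$ be a mixing two-sided subshift of finite type with more than one point. Fix $\alpha>0$ and $d\geq2$, and let $G$ be $\GL$ or $\SL$. For $A\in C^\alpha(\Sigma,G)$ we write
$$A^n(x):=A(\sigma^{n-1}x)\cdots A(x).$$
By a \emph{Gibbs measure} we mean the equilibrium state of a H\"older potential; fully supported Markov measures are examples. The \emph{Lyapunov exponents} of $A$ for a Gibbs measure $\mu$ are
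$$\lambda_i(A):=\lim_{n\to\infty}\frac1n\int\log\sv_i(A^n(x))\,d\mu(x),\qquad 1\leq i\leq d,$$
where $\sv_1\geq\dots\geq\sv_d$ denote singular values.

In the uniform topology, discontinuity is the rule. By the Ma\~n\'e--Bochi theorem \cite{Boc}, an $\mathrm{SL}_2(\R)$-cocycle with a positive exponent is a continuity point only if it is uniformly hyperbolic. In the H\"older topology, Viana \cite{Via08} proved that the top exponent is positive on an open and dense set of $\SL$-cocycles. Continuity has been understood mainly for \emph{fiber-bunched} cocycles, which are close enough to conformal to have invariant holonomies. Backes, Brown and Butler \cite{BBB} proved continuity on that class for $d=2$. Duarte, Klein and Poletti \cite{DKP} proved local H\"older continuity on an open and dense subset of it in every dimension.

Outside this class, Bocker and Viana \cite{BV} found discontinuity points, and their construction was refined in \cite{But,MS}. Butler \cite{But} asked about the generic behavior of H\"older cocycles that are not fiber-bunched, and about the prevalence of discontinuity among them; see also \cite[Section 10.6]{Via14} and \cite{Via20}. Semi-continuity gives a residual set of continuity points, but it does not prevent discontinuity points from being dense in an open set, and it gives no modulus of continuity. Our main result settles this question in every dimension.

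\begin{thmx}\label{thm:A}
There is an open and dense set $\RR\subset C^\alpha(\Sigma,G)$ with the following property. For every Gibbs measure $\mu$, each point of $\RR$ has a neighborhood $\V$ and constants $C,\gamma>0$ such that
$$|\lambda_i(A)-\lambda_i(B)|\leq C\sup_{x\in\Sigma}\|A(x)-B(x)\|^\gamma$$
for all $A,B\in\V$ and $1\leq i\leq d$. In particular, the discontinuity points of the Lyapunov exponents are nowhere dense in $C^\alpha(\Sigma,G)$.
\end{thmx}

To our knowledge, earlier continuity results beyond fiber-bunching need holonomies or domination of some kind, or restrict the perturbations. Freijo and Marin \cite{FM} treat non-uniformly fiber-bunched cocycles with one uniform holonomy. The preprint \cite{But2} announces continuity at irreducible two-dimensional cocycles with canonical holonomies. The results of \cite{AEV,Bar} concern perturbations within the class of i.i.d.\ products. We use none of these results.

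The set $\RR$ is the same in all three of our theorems. Under bunching and typicality assumptions, statistical results like the next one were proved in \cite{GoS,PP,DKP}.

\begin{thmx}\label{thm:B}
For every Gibbs measure $\mu$, each point of $\RR$ has a neighborhood $\V$ on which the following hold for all $1\leq i\leq d$.
\begin{enumerate}
\item There is $C>0$ such that for all $A\in\V$ and $n\geq1$,
$$\Big|\frac1n\int\log\sv_i(A^n)\,d\mu-\lambda_i(A)\Big|\leq C\,\frac{\log 2n}{n}.$$
\item For every $\delta>0$ there are $C,c>0$ such that for all $A\in\V$ and $n\geq2$,
$$\mu\Big\{\Big|\frac1n\log\sv_i(A^n)-\lambda_i(A)\Big|>\delta\Big\}\leq Ce^{-cn/\log n}.$$
\item For every $A\in\V$, the sequence $n^{-1/2}\big(\log\sv_i(A^n)-n\lambda_i(A)\big)$ converges in law to a centered, possibly degenerate, normal distribution.
\end{enumerate}
\end{thmx}

Both theorems come from an estimate on the failure of multiplicativity of norms. For integers $a\leq b$ put $A_{[a,b)}(x):=A^{b-a}(\sigma^ax)$, and write $\|M\|_i:=\|\wedge^iM\|$.

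\begin{defn}
For $a\leq j\leq b$, the \emph{cancellation} in the window $[a,b]$ at the cut $j$ is
$$K_i(a,j,b):=\frac{\|A_{[j,b)}(x)\|_i\,\|A_{[a,j)}(x)\|_i}{\|A_{[a,b)}(x)\|_i}\geq1.$$
We let $K^*_{i,n}(A,x)$ be its maximum over $0\leq a\leq j\leq b\leq n$.
\end{defn}

\begin{thmx}\label{thm:C}
For every Gibbs measure $\mu$, each point of $\RR$ has a neighborhood $\V$ and constants $C>0$ and $\beta\in(0,1]$ such that
$$\mu\{x\colon K^*_{i,n}(A,x)>T\}\leq Cn^3T^{-\beta}$$
for all $A\in\V$, $n\geq1$, $T\geq1$ and $1\leq i\leq d$.
\end{thmx}

Theorem \ref{thm:C} is a probabilistic counterpart of quasi-multiplicativity, which is usually derived from irreducibility \cite{FK} or from the twisting of holonomy loops \cite{Par}. Without holonomies, we derive it from the \emph{roughness} of a typical H\"older function.

The idea is as follows. Consider a grid of points obtained by combining $q$ nearby pasts with $q$ nearby futures. If a deep cancellation occurs at all $q^2$ points, then the small oscillations of $A$ over the grid nearly satisfy an algebraic relation, because $q^2$ conditions are being met with $O(q)$ parameters. An arbitrarily small perturbation destroys this relation, robustly, on one grid in each cylinder along a progression of depths. Finally, a set that misses a grid at many scales has small measure.

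\begin{rem}
The examples of \cite{BV} show that $\RR$ cannot be the whole space. The cocycles in $\RR$ are never locally constant, nor H\"older with an exponent larger than $\alpha$, so Theorem \ref{thm:A} does not decide continuity at such a cocycle. The rate in Theorem \ref{thm:B}(2) is slower than the exponential rate of \cite{DKP} for typical fiber-bunched cocycles, and we do not claim that it is optimal.
\end{rem}

Section \ref{sec:pre} collects notation and elementary lemmas. In Section \ref{sec:rough} we define rough cocycles and show that they are open and dense. We then prove Theorem \ref{thm:C} in Section \ref{sec:C}, Theorem \ref{thm:B} in Section \ref{sec:B}, and Theorem \ref{thm:A} in Section \ref{sec:A}.

\section{Preliminaries}\label{sec:pre}

\subsection{Symbolic dynamics}
Fix $\theta\in(0,1)$. The metric on $\Sigma$ is $\rho(x,y):=\theta^N$, where $N=\min\{|j|\colon x_j\neq y_j\}$. Throughout,
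$$\omega:=\theta^\alpha.$$
A \emph{cylinder of depth $k$} is a nonempty set $Q$ obtained by prescribing $x_{-k},\dots,x_k$. For $k\geq1$ it is a product $Q^-\times Q^+$, where $Q^-$ is its set of pasts $(x_j)_{j\leq0}$ and $Q^+$ is its set of futures $(x_j)_{j\geq1}$.

We write $\|A\|_0$ for the supremum norm, $[A]$ for the $\alpha$-H\"older seminorm, and $\|A\|_\alpha:=\|A\|_0+[A]$. The space $C^\alpha(\Sigma,G)$ consists of all $\alpha$-H\"older maps and carries the topology of $\|\cdot\|_\alpha$. We set $A^0:=\Id$ and $A^{-n}(x):=A^n(\sigma^{-n}x)^{-1}$. A set $\V$ of cocycles is \emph{bounded} if $\|A\|_\alpha$ and $\|A^{-1}\|_0$ are bounded on it. Every cocycle has a bounded neighborhood. We also put
$$H(A):=1+[A]\,\|A^{-1}\|_0.$$

\subsection{Gibbs measures}
Let $\mu$ be a Gibbs measure. The Gibbs property \cite{Bow} implies that $\mu[ww']$ is uniformly comparable to $\mu[w]\mu[w']$ for admissible words $ww'$. Let $\nu_Q^\pm$ be the laws of the future and of the past, conditioned on $Q^\pm$. Then there are $C>0$ and $p\in(0,1)$ with the following properties.
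\begin{itemize}
\item[(G1)] $\mu|_Q\leq C\mu(Q)\,\nu_Q^-\times\nu_Q^+$ for every cylinder $Q$ of depth $k\geq1$.
\item[(G2)] If $Q'\subset Q$ has depth $k+L$, then $\nu_Q^\pm(Q'^{\pm})\geq p^L$.
\item[(G3)] If $g_1,\dots,g_N\geq0$ depend on pairwise disjoint intervals of coordinates, then $\int\prod g_l\,d\mu\leq\prod\big(C\int g_l\,d\mu\big)$.
\end{itemize}
In Section \ref{sec: B0} we also use the following classical facts \cite{Bow,PaP,You}. They hold for every power $\sigma^m$ as well.
\begin{itemize}
\item[(G4)] For $\alpha$-H\"older $g$ we have $|\operatorname{Cov}(g,g\circ\sigma^N)|\leq C\|g\|_\alpha^2e^{-cN}$. The Birkhoff sums of $g$ satisfy the central limit theorem, and their normalized variances converge to the limiting variance.
\item[(G5)] For continuous $g$ and $\delta>0$, the measure of the set where the $n$-th Birkhoff average of $g$ differs from $\int g\,d\mu$ by more than $\delta$ decays exponentially in $n$.
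\end{itemize}

\subsection{Cancellation and sensitivity}
Let $\Mat$ be the space of real $d\times d$ matrices with the operator norm. When $i$ is fixed we write $\pi:=\wedge^i$, and we let $\pi'$ be the derivative of $\pi$ at the identity. Thus $\|\pi'\|=i$. The \emph{sensitivity} of the window $[a,b]$ at the cut $j$ is
$$S_i(a,j,b):=\max_{t\in\Mat,\ \|t\|\leq1}\frac{\|\pi(A_{[j,b)}(x))\,\pi'(t)\,\pi(A_{[a,j)}(x))\|}{\|A_{[a,b)}(x)\|_i}.$$
Given a bounded set of cocycles, choose $\kappa\geq2$ with $\|A(x)\|_i\|A(x)^{-1}\|_i\leq\kappa$ for all $A$, $x$ and $i$. Submultiplicativity gives
\begin{equation}\label{eq:trivial}
\begin{gathered}
S_i\leq iK_i,\qquad K_i(a,j,b)\leq\kappa^{\min(j-a,\,b-j)},\\
K_i(a,j,b)\leq\kappa K_i(a,j,b-1)\quad\text{for }j<b.
\end{gathered}
\end{equation}
In the other direction, a deep cancellation in $\wedge^i$ is visible to first order unless it already occurs in $\wedge^{i-1}$. We set $K_0:=1$.

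\begin{lem}\label{lem:ext}
For every window and cut, $K_i\leq2^dK_{i-1}S_i$.
\end{lem}
\begin{proof}
Let $F$ and $P$ be the products after and before the cut. By singular value decomposition we may take $F=\operatorname{diag}(f)O_1$ and $P=O_2\operatorname{diag}(g)$. Here $O_1,O_2$ are orthogonal, and $f,g$ are non-increasing sequences. Put $O:=O_1O_2$.

The entries of $\wedge^{i-1}(FP)$ are $f_Ig_{I'}\det O_{II'}$, where $|I|=|I'|=i-1$ and $f_I:=\prod_{u\in I}f_u$. Choose $I,I'$ for which this entry has modulus at least $2^{-d}\|FP\|_{i-1}$. Choose $u,v\leq i$ with $u\notin I$ and $v\notin I'$, and let $O_1tO_2$ be the matrix unit at $(u,v)$. Then $\|t\|=1$, and the entry of $\pi(F)\pi'(t)\pi(P)$ indexed by $(I\cup\{u\},I'\cup\{v\})$ is $\pm f_ug_vf_Ig_{I'}\det O_{II'}$. Hence
$$S_i\|FP\|_i\geq2^{-d}f_ig_i\|FP\|_{i-1}.$$
Since $\|F\|_i\|P\|_i=f_ig_iK_{i-1}\|FP\|_{i-1}$, the lemma follows.
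\end{proof}

\subsection{Grids in product spaces}
Let $E\subset X\times Y$ be measurable, and fix $q\geq1$. Choose points $\xi_1,\dots,\xi_q\in X$ and $\eta_1,\dots,\eta_q\in Y$ independently, with laws $\nu_u$ and $\nu'_v$. Let $W((\nu_u);(\nu'_v))$ be the probability that $(\xi_u,\eta_v)\in E$ for all $u,v$. When $\nu_u=\nu$ and $\nu_v'=\nu'$ for all $u,v$, we write $W(\nu;\nu')$. The next lemma consists of the Sidorenko and weakly norming inequalities for complete bipartite graphs; see \cite{Hat}.

\begin{lem}\label{lem:grid}
We have
$$(\nu\times\nu')(E)^{q^2}\leq W(\nu;\nu')\qquad\text{and}\qquad W((\nu_u);(\nu'_v))\leq\prod_{u,v}W(\nu_u;\nu'_v)^{1/q^2}.$$
\end{lem}
\begin{proof}
Put $f_u(\eta_1,\dots,\eta_q):=\nu_u\{\xi\colon(\xi,\eta_v)\in E\text{ for all }v\}$. By H\"older's inequality,
$$W=\int\prod_uf_u\leq\prod_u\Big(\int f_u^q\Big)^{1/q}.$$
The integral $\int f_u^q$ is the value of $W$ when all the $\xi$'s have law $\nu_u$. Repeating the argument in the other variable proves the second inequality. The first follows from two applications of Jensen's inequality.
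\end{proof}

\section{Rough cocycles}\label{sec:rough}

In this section $G=\GL$. We fix
$$q:=2d^2+1,$$
and we give the space $\Mat^{q\times q}$ of arrays $(X_{uv})_{1\leq u,v\leq q}$ the norm $\max_{u,v}\|X_{uv}\|$.

\subsection{Degenerate arrays}

\begin{defn}\label{defn:Z}
An array $(X_{uv})$ is \emph{degenerate} if there are $1\leq i\leq d$, $r\in\R$ and $P_1,\dots,P_q,F_1,\dots,F_q\in\GL$ with the following property. For each $(u,v)$, some matrix entry of the affine map
$$t\mapsto\pi(F_v)\big(r\,\Id+\pi'(t)\big)\pi(P_u),\qquad\pi=\wedge^i,$$
is non-constant and vanishes at $t=X_{uv}$. We denote the set of degenerate arrays by $Z$.
\end{defn}

\begin{lem}\label{lem:porous}
There is $c_0>0$ such that every closed ball of radius $\delta>0$ in $\Mat^{q\times q}$ contains a point at distance at least $c_0\delta$ from $Z$.
\end{lem}
\begin{proof}
There are finitely many choices of $i$ and of the $q^2$ matrix entries. Once these and the parameters $r,P_u,F_v$ are fixed, each $X_{uv}$ is confined to an affine hyperplane. So $Z$ is a semialgebraic set of dimension at most
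$$1+2qd^2+q^2(d^2-1)<q^2d^2.$$
It therefore lies in the zero set of a nonzero polynomial \cite[Section 2.8]{BCR}.

Rescale the given ball to the unit ball. The polynomial becomes a nonzero polynomial $f$ of the same degree. Norms on polynomials of bounded degree are equivalent, so
$$\sup_{\|X\|\leq2}\|Df(X)\|\leq C\sup_{\|X\|\leq1}|f(X)|$$
with $C\geq1$ independent of the ball. Hence $f$ has no zero at distance less than $1/C$ from a point where $|f|$ attains its maximum on the unit ball.
\end{proof}

\subsection{A grid in each cylinder}

\begin{lem}\label{lem:marker}
There is $\ell\geq1$, and for each symbol $e$ there are right-infinite sequences $f_0^e,\dots,f_q^e$ that may follow $e$, with the following properties. Call the prefixes of length $\ell$ of all these sequences \emph{markers}.
\begin{enumerate}
\item For each $e$, the markers of $f^e_0,\dots,f^e_q$ are distinct.
\item No marker occurs in any $f^e_v$ except at the initial position.
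\end{enumerate}
The symmetric statement holds, with the same $\ell$, for left-infinite sequences $g^e_0,\dots,g^e_q$ that may precede $e$.
\end{lem}
\begin{proof}
Take an admissible right-infinite sequence $y$ that is eventually periodic but not periodic. Its proper tails are finite in number and differ from $y$. So for every large $\ell_1$, its prefix of length $\ell_1$ occurs in $y$ only once. By mixing, for some $\ell_0$ each symbol $e$ can be joined to $y$ by $q+1$ distinct words $c^e_v$ of length $\ell_0$. Put $f_v^e:=c_v^ey$ and $\ell:=\ell_0+\ell_1$. The left-infinite case is the same, and increasing $\ell_1$ on one side gives a common $\ell$.
\end{proof}

Let $Q$ be the cylinder of depth $k\geq1$ given by the word $w=w_{-k}\cdots w_k$. Define
$$y_Q^{uv}:=g_u^{w_{-k}}\,w\,f_v^{w_k}\in Q\quad(0\leq u,v\leq q),\qquad z_Q:=y_Q^{00}.$$
For $x\in Q$, let $x^-$ have the past of $x$ and the future of $z_Q$. Let $x^+$ have the past of $z_Q$ and the future of $x$. Put $x^{(j)}:=x^-$ for $j<0$ and $x^{(j)}:=x^+$ for $j\geq0$. Then
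\begin{equation}\label{eq:close}
\rho(\sigma^jx,\sigma^jx^{(j)})\leq\theta^{k+|j|}\qquad\text{for all }j\in\Z.
\end{equation}
Given $J\geq1$, we define
\begin{equation}\label{eq:X}
X_Q^A(x):=\omega^{-k}\sum_{|j|\leq J}A^{j+1}(z_Q)^{-1}\big(A(\sigma^jx)-A(\sigma^jx^{(j)})\big)A^j(z_Q),
\end{equation}
and we form the array $\mathbf X_Q^A:=\big(X_Q^A(y_Q^{uv})\big)_{1\leq u,v\leq q}$.

Let $\V$ be bounded. It is immediate from \eqref{eq:close} and \eqref{eq:X} that there is $C_J$, depending only on $\V$ and $J$, such that for all $A,B\in\V$, all $Q$ of depth $k$, and all $x,y\in Q$,
\begin{gather}
\|X_Q^A(x)\|\leq C_J,\qquad\|X_Q^A(x)-X_Q^A(y)\|\leq C_J\,\omega^{-k}\rho(x,y)^\alpha,\label{eq:Xx}\\
\|X_Q^A(x)-X_Q^B(x)\|\leq C_J\min\big\{\|A-B\|_\alpha,\ \omega^{-k}\|A-B\|_0\big\}.\label{eq:XA}
\end{gather}

\subsection{Openness and density}
Put $C_0:=2^{d+2}/(1-\omega)$.

\begin{defn}
A cocycle $A\in C^\alpha(\Sigma,\GL)$ is \emph{rough} if there are $J,L\geq1$ such that
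\begin{equation}\label{eq:rough}
\inf_Q\dist(\mathbf X_Q^A,Z)>C_0H(A)\,\omega^J,
\end{equation}
where $Q$ runs over all cylinders whose depth is a positive multiple of $L$.
\end{defn}

\begin{prop}\label{prop:dense}
For fixed $J$ and $L$, condition \eqref{eq:rough} is open. Rough cocycles are dense in $C^\alpha(\Sigma,\GL)$.
\end{prop}
\begin{proof}
Openness follows from \eqref{eq:XA} and the continuity of $H$.

For density, let $\V$ be a bounded ball of radius $\delta_0$ around a cocycle $A$. Let $N$ bound $\|B\|_0$ and $H(B)$ for $B\in\V$. Put $\delta:=\delta_0(1-\omega)\omega^\ell/(4N)$. Choose first $J$ and then $L$ so that
\begin{equation}\label{eq:JL}
C_0N\omega^J<\frac{c_0\delta}2\qquad\text{and}\qquad\frac{C_JN\omega^L}{1-\omega}<\frac{c_0}2.
\end{equation}

We construct $A_0=A$ and $A_k=A_{k-L}+\psi_k$ for $k=L,2L,\dots$. Each $\psi_k$ will be constant on cylinders of depth $k+\ell$ and will satisfy $\|\psi_k\|_0\leq N\delta\omega^k$. If $\rho(x,y)=\theta^n$, then $\psi_k(x)=\psi_k(y)$ unless $k\geq n-\ell$. So every partial sum of the series $\sum\psi_k$, and the full sum, has $\alpha$-H\"older norm at most $3N\delta\omega^{-\ell}/(1-\omega)<\delta_0$. Thus all the $A_k$ lie in $\V$, and so does their uniform limit $B$.

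Suppose $A_{k-L}$ has been constructed. For each $Q$ of depth $k$, Lemma \ref{lem:porous} gives an array $Y_Q$ with
$$\|Y_Q\|\leq\delta\qquad\text{and}\qquad\dist(\mathbf X_Q^{A_{k-L}}+Y_Q,Z)\geq c_0\delta.$$
For $1\leq u,v\leq q$, define
$$\psi_k:=\omega^kA_{k-L}(z_Q)\,(Y_Q)_{uv}$$
on the cylinder of depth $k+\ell$ containing $y_Q^{uv}$. These cylinders are pairwise disjoint by Lemma \ref{lem:marker}(1). Set $\psi_k:=0$ elsewhere.

A point in the support of $\psi_k$ carries a marker in positions $k+1,\dots,k+\ell$ and a marker in positions $-k-\ell,\dots,-k-1$. By Lemma \ref{lem:marker}(2), we have $\psi_k(\sigma^jy_Q^{uv})=0$ for all $j\neq0$ and $0\leq u,v\leq q$. Also $\psi_k(y_Q^{uv})=0$ if $u=0$ or $v=0$.

Now $(y_Q^{uv})^-=y_Q^{u0}$ and $(y_Q^{uv})^+=y_Q^{0v}$. So when $A_{k-L}$ is replaced by $A_k$ in \eqref{eq:X} at $x=y_Q^{uv}$, the only matrix that changes is the value of the cocycle at $x$ itself, in the term $j=0$. Therefore
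$$\mathbf X_Q^{A_k}=\mathbf X_Q^{A_{k-L}}+Y_Q.$$

Finally, $\|B-A_k\|_0\leq N\delta\omega^{k+L}/(1-\omega)$. By \eqref{eq:XA} and \eqref{eq:JL}, $\dist(\mathbf X_Q^B,Z)\geq c_0\delta/2$ for every $Q$ whose depth is a positive multiple of $L$. By \eqref{eq:JL} again, $B$ is rough.
\end{proof}

For $G=\GL$, we let $\RR$ be the set of rough cocycles. For $G=\SL$, we let $\RR$ be the set of $A$ such that $gA$ is rough for some positive $\alpha$-H\"older function $g$. This set is open. It is also dense: if rough cocycles $B$ tend to $A\in C^\alpha(\Sigma,\SL)$, then $(\det B)^{-1/d}B$ lies in $\RR$ and tends to $A$.

\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

Cancellations do not change when a cocycle is multiplied by a scalar function, so we may assume $G=\GL$. Fix a bounded open set $\V$ on which \eqref{eq:rough} holds with the same $J$ and $L$. In this section, constants may depend on $\V$, $J$, $L$ and $\mu$. They never depend on $A\in\V$, on the window, or on $T$.

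Choose $\tau\in(0,1)$ with $\kappa^{2\tau}\omega<1$, and put $\ep:=\tau/5$. Fix $i$, and write $K=K_i$ and $S=S_i$.

\begin{defn}
Given $A\in\V$, $a\leq0\leq b$ and $T\geq1$, the \emph{critical set} $E=E(a,b,T)$ consists of the points $x$ at which
\begin{itemize}
\item[(E1)] $S(a,0,b)\geq T$, and $S(a,j,b)\leq S(a,0,b)$ for all $a\leq j\leq b$;
\item[(E2)] $K(a',j,b')\leq T^{1+\ep}$ for all $a\leq a'\leq j\leq b'\leq b$.
\end{itemize}
A depth $k$ is \emph{adapted} to $T$ if $T^{-1+\ep}\leq\omega^k\leq T^{-1+2\ep}$.
\end{defn}

We will show that critical sets are small, and that every deep cancellation produces a visit to one of them.

\subsection{Linearization at a critical point}

\begin{prop}\label{prop:lin}
The following holds for all large $T$. Let $Q$ be a cylinder of adapted depth $k$, let $x\in E\cap Q$, and put
$$P:=A_{[a,0)}(x^-),\qquad F:=A_{[0,b)}(x^+).$$
Then some matrix entry of $t\mapsto\pi(F)(\omega^{-k}\Id+\pi'(t))\pi(P)$ is non-constant and vanishes at a point $X'$ with
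$$\|X'-X_Q^A(x)\|\leq\frac{3\cdot2^d}{1-\omega}H(A)\,\omega^J.$$
\end{prop}

\begin{proof}
Write $H=H(A)$, $X=X_Q^A(x)$, $U=T^{1+\ep}$ and $M_{[a',b')}=A_{[a',b')}(x)$. Put $\Pi:=\pi(M_{[a,b)})$. Define linear maps on $\Mat$ by
$$\LL_0(t):=\pi(M_{[0,b)})\pi'(t)\pi(M_{[a,0)}),\qquad\LL(t):=\pi(F)\pi'(t)\pi(P).$$
Since $\|\LL_0\|=S(a,0,b)\|\Pi\|$, condition (E1) and the choice of $k$ give
\begin{equation}\label{eq:Pi}
U\|\Pi\|\leq T^\ep\|\LL_0\|\qquad\text{and}\qquad\|\Pi\|\leq\omega^kT^{-\ep}\|\LL_0\|.
\end{equation}
Moreover $T\leq i\kappa^{\min(|a|,b)}$ by \eqref{eq:trivial}. So $|a|>J$ and $b>J$ when $T$ is large.

\smallskip
\noindent\emph{Step 1: expansion.}
For $a\leq j<b$, write
$$A(\sigma^jx^{(j)})=A(\sigma^jx)(\Id+t_j),\qquad\pi(\Id+t_j)=\Id+N_j.$$
By \eqref{eq:close},
$$\|t_j\|\leq H\omega^{k+|j|},\qquad\|N_j\|\leq C\omega^{k+|j|},\qquad\|N_j-\pi'(t_j)\|\leq C\omega^{2k+2|j|}.$$
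Multiplying out gives
$$\pi(FP)=\sum_{I\subset[a,b)}\Pi_I,$$
where $\Pi_I$ is obtained from the product $\Pi$ by inserting $N_j$ at each cut $j\in I$.

Put $w_j:=\min(U,\kappa^{2|j|})$. Since $w_j\leq U^{1-\tau}\kappa^{2\tau|j|}$ and $\kappa^{2\tau}\omega<1$,
$$\sum_jw_j\|N_j\|\leq C\omega^kU^{1-\tau}\leq CT^{3\ep-\tau}=CT^{-2\ep}.$$
Consequently
\begin{equation}\label{eq:prod}
\prod_j(1+w_j\|N_j\|)-1\leq CT^{-2\ep}.
\end{equation}

\smallskip
\noindent\emph{Step 2: terms of higher order.}
The norm of $\Pi_I$ is at most $\prod_{j\in I}\|N_j\|$ times the product of the norms of the pieces into which $I$ cuts the window. We estimate the latter product by making the cuts one at a time. Each cut multiplies it by the cancellation of the piece being cut.

Begin with a cut $j_1\in I$ of least modulus. By (E2), it costs a factor of at most $U$. Each later cut $j$ splits a piece that has an endpoint within distance $|j-j_1|\leq2|j|$ of $j$. By (E2) and \eqref{eq:trivial}, it costs at most $w_j$. Using \eqref{eq:prod} and \eqref{eq:Pi}, we obtain
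$$\sum_{|I|\geq2}\|\Pi_I\|\leq U\|\Pi\|\Big(\sum_{j_1}\|N_{j_1}\|\Big)\,CT^{-2\ep}\leq C\omega^kT^{-\ep}\|\LL_0\|.$$

In the terms with $|I|=1$ we replace $N_j$ by $\pi'(t_j)$. The total error is at most
$$C\omega^{2k}U\|\Pi\|\leq C\omega^kT^{-1+3\ep}\|\LL_0\|\leq C\omega^kT^{-\ep}\|\LL_0\|.$$
The term $\Pi_\emptyset=\Pi$ obeys the same bound by \eqref{eq:Pi}. Thus
\begin{equation}\label{eq:first}
\pi(FP)=\sum_{a\leq j<b}\pi(M_{[j,b)})\pi'(t_j)\pi(M_{[a,j)})+O\big(\omega^kT^{-\ep}\|\LL_0\|\big).
\end{equation}

\smallskip
\noindent\emph{Step 3: terms of first order.}
By the maximality in (E1), the $j$-th term of \eqref{eq:first} has norm at most $\|t_j\|\,\|\LL_0\|$. So the terms with $|j|>J$ contribute at most $2H\omega^{k+J}\|\LL_0\|/(1-\omega)$.

Next, $M_{[j,b)}=M_{[0,b)}A^j(x)^{-1}$ and $M_{[a,j)}=A^j(x)M_{[a,0)}$. Hence the $j$-th term equals $\LL_0(A^j(x)^{-1}t_jA^j(x))$. For $|j|\leq J+1$ we have $A^j(x)=A^j(z_Q)+O(\omega^k)$. Comparing with \eqref{eq:X},
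$$\sum_{|j|\leq J}A^j(x)^{-1}t_jA^j(x)=-\omega^kX+O(\omega^{2k}).$$
It follows that
\begin{equation}\label{eq:L0}
\|\omega^{-k}\pi(FP)+\LL_0(X)\|\leq\Big(\frac{2H\omega^J}{1-\omega}+CT^{-\ep}\Big)\|\LL_0\|.
\end{equation}

\smallskip
\noindent\emph{Step 4: replacing $\LL_0$ by $\LL$.}
Expand $\pi(F)$ and $\pi(P)$ separately, as in Step 1. The windows $[0,b]$ and $[a,0]$ have an endpoint at $0$, so now every cut $j$ costs at most $w_j$. By \eqref{eq:prod},
\begin{align*}
\|\pi(F)-\pi(M_{[0,b)})\|&\leq CT^{-2\ep}\|M_{[0,b)}\|_i,\\
\|\pi(P)-\pi(M_{[a,0)})\|&\leq CT^{-2\ep}\|M_{[a,0)}\|_i.
\end{align*}
By (E2) and \eqref{eq:Pi}, this gives
$$\|\LL-\LL_0\|\leq CT^{-2\ep}U\|\Pi\|\leq CT^{-\ep}\|\LL_0\|.$$
Recall that $\|X\|\leq C_J$ and $H\geq1$. So for large $T$, \eqref{eq:L0} yields
$$\|\omega^{-k}\pi(FP)+\LL(X)\|\leq\frac{3H\omega^J}{1-\omega}\|\LL\|.$$

The matrices $\LL(t)$ have size $\binom di\leq2^d$. Hence some matrix entry of $\LL$ is a linear functional of norm at least $2^{-d}\|\LL\|>0$. The corresponding entry of $\omega^{-k}\pi(FP)+\LL(\cdot)$ vanishes within the stated distance of $X$.
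\end{proof}

\subsection{Critical sets are small}
Fix a multiple $L'$ of $L$ with $C_J\omega^{L'}\leq\omega^J$.

\begin{lem}\label{lem:forbid}
Let $T$ be large, and let $Q$ be a cylinder whose depth $k$ is adapted and is a multiple of $L'$. Then there are no $\xi_1,\dots,\xi_q\in Q^-$ and $\eta_1,\dots,\eta_q\in Q^+$ such that, for all $1\leq u,v\leq q$, the point $x^{uv}:=(\xi_u,\eta_v)$ lies in $E$ and in the same cylinder of depth $k+L'$ as $y_Q^{uv}$.
\end{lem}
\begin{proof}
Suppose such points exist. The point $(x^{uv})^-$ depends only on $u$, and $(x^{uv})^+$ depends only on $v$. So the matrices that Proposition \ref{prop:lin} attaches to $x^{uv}$ have the form $P_u$ and $F_v$. The points $X'_{uv}$ that it provides therefore form a degenerate array, with $r=\omega^{-k}$.

By \eqref{eq:Xx}, $\|X_Q^A(x^{uv})-X_Q^A(y_Q^{uv})\|\leq\omega^J$. Hence
$$\dist(\mathbf X_Q^A,Z)\leq\omega^J+\frac{3\cdot2^d}{1-\omega}H(A)\omega^J\leq C_0H(A)\omega^J.$$
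This contradicts \eqref{eq:rough}.
\end{proof}

\begin{prop}\label{prop:small}
There are $C,\beta_0>0$ such that $\mu(E(a,b,T))\leq CT^{-\beta_0}$ for all $A\in\V$, $a\leq0\leq b$ and $T\geq1$.
\end{prop}
\begin{proof}
We may assume that $T$ is large. For a cylinder $Q$, let $W(Q):=W(\nu_Q^-;\nu_Q^+)$ be the grid probability of Lemma \ref{lem:grid} for the set $E\cap Q\subset Q^-\times Q^+$.

Let $Q$ be as in Lemma \ref{lem:forbid}. Choose $\xi_u$ and $\eta_v$ at random, and condition on their coordinates up to depth $k+L'$. By Lemma \ref{lem:grid}, the conditional probability that all $(\xi_u,\eta_v)$ lie in $E$ is at most $\max_{Q'}W(Q')$, where $Q'\subset Q$ runs over cylinders of depth $k+L'$.

Consider the outcome in which each $\xi_u$ matches the past of $y_Q^{u0}$ and each $\eta_v$ matches the future of $y_Q^{0v}$. By (G2), it has probability at least $p^{2qL'}$. For this outcome the conditional probability is zero, by Lemma \ref{lem:forbid}. Thus
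$$W(Q)\leq(1-p^{2qL'})\max_{Q'}W(Q').$$

The adapted multiples of $L'$ are consecutive multiples, and their number is at least
$$\frac{\ep\log T}{L'|\log\omega|}-1.$$
Let $k_1$ be the smallest. Iterating the last inequality gives $W(Q)\leq CT^{-\beta_1}$ for all $Q$ of depth $k_1$, with some $\beta_1>0$. By (G1) and Lemma \ref{lem:grid},
$$\mu(E)\leq C\sum_{Q\text{ of depth }k_1}\mu(Q)\,W(Q)^{1/q^2}\leq CT^{-\beta_1/q^2}.\qedhere$$
\end{proof}

\subsection{From cancellations to critical sets}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We use induction on $i$, starting from $K_0\equiv1$. Let $T$ be large, and suppose that
$$K^*_{i,n}(A,x)>T^{1+\ep}\qquad\text{and}\qquad K^*_{i-1,n}(A,x)\leq T^{\ep/2}.$$
By Lemma \ref{lem:ext}, some window in $[0,n]$ has a cut with $S_i\geq T$. Let $[a,b]$ be a shortest such window. It has positive length, since $S_i(a,a,a)=i$. Let $j_0$ maximize $S_i(a,\cdot,b)$.

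On all shorter windows $S_i<T$, and so $K_i\leq2^dT^{1+\ep/2}$ there by Lemma \ref{lem:ext}. By \eqref{eq:trivial}, on $[a,b]$ itself we have $K_i\leq\kappa2^dT^{1+\ep/2}\leq T^{1+\ep}$. Therefore
$$\sigma^{j_0}x\in E(a-j_0,\,b-j_0,\,T).$$

There are at most $(n+1)^3$ triples $(a,j_0,b)$. Proposition \ref{prop:small} and the invariance of $\mu$ give
$$\mu\{K^*_{i,n}>T^{1+\ep}\}\leq\mu\{K^*_{i-1,n}>T^{\ep/2}\}+Cn^3T^{-\beta_0}.$$
This completes the induction for large $T$. Bounded $T$ is covered by enlarging the constant.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}\label{sec: B0}

Let $\V$ be a bounded neighborhood as in Theorem \ref{thm:C}. Fix $i$, and for $A\in\V$ put
$$\phi_n:=\log\|A^n\|_i,\qquad\Lambda_n(A):=\frac1n\int\phi_n\,d\mu,\qquad\Lambda(A):=\lambda_1(A)+\dots+\lambda_i(A).$$
Thus $\Lambda=\lim\Lambda_n=\inf\Lambda_n$. The function $\log\sv_i(A^n)$ is the difference of the functions $\phi_n$ for the indices $i$ and $i-1$. So it suffices to prove (1) and (2) for $\phi_n$ and $\Lambda$.

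Write $K_n^*=K^*_{i,n}$. Integrating the tail bound of Theorem \ref{thm:C} gives
\begin{equation}\label{eq:moments}
\|\log K_n^*\|_{L^2(\mu)}\leq C\log2n,\qquad\int(K_n^*)^{\beta/2}\,d\mu\leq Cn^3.
\end{equation}
For even $h$, put
$$g_h:=\phi_{h/2}+\phi_{h/2}\circ\sigma^{h/2}-\phi_h.$$
Then $0\leq g_h\leq\log K_h^*$ and $\|g_h\|_\alpha\leq C^h$.

\subsection{Rate of convergence}
By \eqref{eq:moments},
$$\Lambda_n-\Lambda_{2n}=\frac1{2n}\int g_{2n}\,d\mu\leq C\,\frac{\log2n}n.$$
Summing over $n,2n,4n,\dots$ gives
\begin{equation}\label{eq:rate}
0\leq\Lambda_n(A)-\Lambda(A)\leq C\,\frac{\log2n}n.
\end{equation}
This proves (1).

\subsection{Dyadic decomposition}
Let $m$ be a power of $2$, and let $n\geq m$. The interval $[0,m\lfloor n/m\rfloor)$ is a union of at most $1+\log_2n$ maximal dyadic intervals. Halving these repeatedly down to length $m$ gives
\begin{equation}\label{eq:dyadic}
\phi_n=\Phi_m-\sum_hD_h+r_n.
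\end{equation}
Here $h$ runs over those of $2m,4m,\dots$ that do not exceed $n$, and
$$\Phi_m:=\sum_{0\leq l<\lfloor n/m\rfloor}\phi_m\circ\sigma^{lm},\qquad D_h:=\sum_{0\leq l<\lfloor n/h\rfloor}g_h\circ\sigma^{lh},$$
$$|r_n|\leq Cm+(\log_2n)\log K_n^*.$$

\subsection{Large deviations}
Choose $R\in\N$ so that, for every $h$, the function $g_h$ oscillates by at most $1$ on cylinders of depth $Rh$. Replace $g_h$ by its maximum on each such cylinder. The terms of $D_h$ whose indices $l$ lie in one residue class modulo $2R+1$ then depend on disjoint intervals of coordinates.

Put $t:=\beta/(4R+2)$. H\"older's inequality over the residue classes, together with (G3) and \eqref{eq:moments}, gives
$$\int e^{tD_h}\,d\mu\leq(Ch^3)^{n/h}.$$
Hence
$$\mu\Big\{D_h>\frac{n\log(Ch^3)}{th}+\frac{\delta n}{\log_2n}\Big\}\leq e^{-t\delta n/\log_2n}.$$

Fix $m$ so large that $\Lambda_m-\Lambda\leq\delta$ on $\V$, and that the sum of $\log(Ch^3)/(th)$ over $h=2m,4m,\dots$ is at most $\delta$. There are at most $\log_2n$ values of $h$ in \eqref{eq:dyadic}. So $0\leq\sum_hD_h\leq2\delta n$ outside a set of measure $Ce^{-cn/\log n}$. By Theorem \ref{thm:C}, $|r_n|\leq Cm+\delta n$ outside a set of measure $Ce^{-cn/\log n}$.

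As $A$ ranges over $\V$, the functions $\phi_m$ form a precompact set in the uniform norm. Applying (G5) for $\sigma^m$ to a finite net of this set, we obtain $|\Phi_m-n\Lambda_m|\leq\delta n+Cm$ outside a set of measure $Ce^{-cn}$, uniformly on $\V$. By \eqref{eq:dyadic}, $|\phi_n-n\Lambda|\leq5\delta n+Cm$ outside a set of measure $Ce^{-cn/\log n}$. Since $\delta$ is arbitrary, this proves (2).

\subsection{Central limit theorem}
Fix $A\in\V$. By \eqref{eq:moments} and (G4),
$$|\operatorname{Cov}(g_h,g_h\circ\sigma^{lh})|\leq\min\big\{C\log^22h,\ C^he^{-clh}\big\}.$$
Summing over $l$ gives $\Var D_h\leq C(n/h)\log^22h$. So \eqref{eq:dyadic}, \eqref{eq:moments} and \eqref{eq:rate} imply
\begin{equation}\label{eq:L2}
\limsup_{n\to\infty}\frac1{\sqrt n}\Big\|(\phi_n-n\Lambda)-\Big(\Phi_m-\int\Phi_m\,d\mu\Big)\Big\|_{L^2(\mu)}\leq C\,\frac{\log2m}{\sqrt m}.
\end{equation}

Subtract the approximations \eqref{eq:L2} for the indices $i$ and $i-1$. The sequence in (3) is then approximated in $L^2$, up to an error that tends to $0$ with $m\to\infty$, by normalized centered Birkhoff sums of the H\"older function $\log\sv_i(A^m)$ under $\sigma^m$. By (G4), these converge in law to $\mathcal N(0,v_m^2)$, and their $L^2$ norms converge to $v_m$. By \eqref{eq:L2}, the numbers $v_m$ form a Cauchy sequence. Letting $m\to\infty$ proves (3). \qed

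\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

We keep the notation of Section \ref{sec:B}. Deducing H\"older continuity from a rate of convergence and a finite-scale comparison is a familiar scheme; compare \cite{GS}. Here Theorem \ref{thm:C} makes the finite-scale comparison polynomial in $n$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
The set $\RR$ is open and dense by Section \ref{sec:rough}. Let $A,B\in\V$, and put $\delta:=\|A-B\|_0$. We may assume $0<\delta\leq1$. Write
$$\pi(B(\sigma^jx))=\pi(A(\sigma^jx))(\Id+N_j),\qquad\|N_j\|\leq C\delta.$$
Expand $\pi(B^n(x))$ as a sum over sets of cuts, as in the proof of Proposition \ref{prop:lin}. If $K^*_{i,n}(A,x)\leq T$, then each cut costs at most $T$, and so
$$\|B^n(x)\|_i\leq\|A^n(x)\|_i\,(1+C\delta T)^n.$$
At all other points we use the trivial bound $\log\|B^n(x)\|_i-\log\|A^n(x)\|_i\leq Cn$. By Theorem \ref{thm:C},
$$\Lambda_n(B)\leq\Lambda_n(A)+C\delta T+Cn^3T^{-\beta}.$$
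Combining this with \eqref{eq:rate}, we get
$$\Lambda(B)\leq\Lambda(A)+C\Big(\frac{\log2n}n+\delta T+n^3T^{-\beta}\Big).$$

Take $T:=\delta^{-1/2}$ and $n:=\lceil\delta^{-\beta/8}\rceil$. Then $\Lambda(B)\leq\Lambda(A)+C\delta^{\beta/9}$. Exchanging $A$ and $B$ gives the reverse bound. This holds for every sum $\lambda_1+\dots+\lambda_i$, so the theorem follows with $\gamma=\beta/9$.
\end{proof}

\end{document}
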